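# THE OUTSIDE OF THE SPACE OF PUNCTURED TORUS GROUPS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We determine all discrete non-elementary groups of Möbius transformations generated by two elements with parabolic commutator, together with all such generating pairs. The relations in such a group follow from at most two powers of simple closed curves on the punctured torus. In particular, a torsion-free group of this kind is free. The proof combines orbifold surgery, reduction modulo 2, and a counting argument for tilings by rectangles.

Let $F$ be the fundamental group of a once-punctured torus and $\kappa\in F$ the loop around the puncture. The *primitive* elements of $F$, those belonging to a basis, are the non-separating simple closed curves. Up to conjugation and inversion they are enumerated by their *slopes*. Two slopes are *neighbors* if the curves meet once.

A representation $\rho\colon F\to \mathrm{PSL}(2,\mathbb C)$ is *type-preserving* if its image is non-elementary and $\rho(\kappa)$ is parabolic. Such representations are parameterized by the nonzero points of the Markoff surface
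$$x^2+y^2+z^2=xyz,$$
where $x,y,z$ are the traces of three mutually neighboring slopes. Minsky [18] classified those that are discrete and injective. The locus $x=2$ contains Maskit's embedding of Teichmüller space and consists of the groups
$$G[\mu]=\langle\, z\mapsto z+2,\ \ z\mapsto \mu+1/z\,\rangle .$$
Parkkonen [19] found discrete groups $G[\mu]$ with torsion accumulating at each cusp of the embedding. He asked which groups outside the embedding are discrete, and what their quotients are. We answer these two questions on the whole Markoff surface.

**7.1. Theorem.** *Let $\rho$ be a type-preserving representation with discrete image. Then exactly one of the following holds.*

(1) *$\rho$ is injective.*

(2) *$\ker\rho=\langle\!\langle\alpha^m\rangle\!\rangle$, where $\alpha$ is primitive and $m\ge2$.*

(3) *$\ker\rho=\langle\!\langle\alpha^m,\beta^n\rangle\!\rangle$, where $\alpha,\beta$ are primitive with different slopes and $m,n\ge 2$. If $m=n=2$, the two slopes have no common neighbor.*

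Case (2) is realized by the Koebe groups of [19]. The groups of case (3) are rigid.

**7.2. Theorem.** *All the data allowed in case (3) occur. In case (3), $\alpha$ and $\beta$ can be chosen so that $\mathbb H^3/\rho(F)$ is obtained from the product of the punctured torus with an interval by attaching singular two-handles of orders $m$ and $n$ along $\alpha$ and $\beta$, on opposite sides. This orbifold is geometrically finite, and its hyperbolic structure is unique up to isometry. Its conformal boundary has one component $S^2(k,k,\infty)$ for each of $k=m,n$ that is at least $3$.*

**7.3. Corollary.** *A torsion-free non-elementary Kleinian group generated by two elements with parabolic commutator is free. In particular, the fundamental group of a hyperbolic 3-manifold of finite volume has no such generating pair.*

The closest earlier result concerns the locus $x=0$, whose groups are commensurable with groups generated by two parabolics. Extending work of Adams [1], Agol announced a classification of the non-free discrete groups generated by two parabolics, and of their parabolic generating pairs. Proofs were given by Akiyoshi, Ohshika, Parker, Sakuma and Yoshida [3] and by Aimi, Lee, Sakai and Sakuma [2]. Martin and Schillewaert [15] treat two elliptic generators of even order.

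The surgeries in Section 2 and Lemma 3.1 follow Agol's method as presented in [3]. A group with two parabolic generators is normalized by a half-turn about the line joining their fixed points. Our groups have no such symmetry, and cusps of type $(3,3,3)$ need a different argument. The diagrams of Section 4 are related to the small cancellation methods of Lee and Sakuma [14]. Rectangles that avoid a lattice are familiar from Guéritaud's description of veering triangulations [11].

## Plan of the paper

Section 1 introduces the model orbifolds. Sections 2 and 3 show that every discrete group is the group of a model. It then remains to show that the generating pair is the standard one. In Section 4 we represent a generating pair by a tiled surface. Section 5 reduces the problem to a few exceptional tilings, which are excluded in Section 6. The main results are proved in Section 7.

## NOTATION

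We write $\mathbb T=\mathbb R^2/\Lambda$ for a torus and identify $F$ with $\pi_1(\mathbb T\setminus 0)$. Slopes are primitive vectors of $\Lambda$ up to sign. The normal closure is denoted by $\langle\!\langle\ \rangle\!\rangle$. Orbifolds are orientable, and a *half-turn* is a rotation of order two. A cusp is *rigid* if its cross-section is a sphere with three cone points.

## 1. HALF-TURNS AND MODEL ORBIFOLDS

Let $\rho$ be type-preserving with image $G$, and let $A,B$ be the images of a basis. There is a half-turn $Q$ that conjugates $A$ and $B$ to their inverses (see Jørgensen [12]). Then $P=AQ$ and $R=QB$ are half-turns, and $K=PQR$ satisfies $K^2=AB^{-1}A^{-1}B$. So $K$ is parabolic, and we let $\infty$ be its fixed point. The group
$$\Gamma=\langle P,Q,R\rangle$$
contains $G$ with index at most two. It is a quotient of $\Pi=\pi_1S^2(2,2,2,\infty)$, which contains $F$ with index two. Every slope is represented by $X=QR=PK$ for a suitable basis. If $K(z)=z+1$, the lower left entry of $P$ is $\pm\operatorname{tr}X$. Shimizu's lemma therefore gives:

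(1.1) *If $G$ is discrete, the trace of a primitive element is $0$ or has modulus at least $1$.*

Adding the relation $K^2=1$ to $\Pi$ gives $\overline\Pi=\mathbb Z^2\rtimes\mathbb Z_2$. Call $P,Q,R,K$ *odd*, and call products of an even number of them *even*. A quotient of $\overline\Pi$ in which parity is not well defined is abelian of exponent at most two. In every other quotient the even elements form an abelian subgroup of index two, and the odd elements are involutions that invert it.

If two neighboring slopes have traces $x,y$, the traces of their two common neighbors add up to $xy$.

**1.1. Lemma** (compare Bowditch [7]). *Suppose that $|x|,|y|,|z|>2$ and that $x/yz$, $y/zx$, $z/xy$ have real parts in $(0,\frac12]$. Then $\rho$ is quasi-Fuchsian.*

*Proof.* The three quotients have sum $1$, and the product of two of them is the inverse square of the remaining trace. Multiply their imaginary parts by $s\in[0,1]$. This gives a path from a Fuchsian representation to $\rho$ along which the hypotheses hold.

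The condition on the real parts gives $|xy-z|\ge|xy|/2$, and similarly for the other two traces. By induction, traces grow exponentially with the distance from the initial triple in the Farey tree. So no primitive element is parabolic, and only finitely many slopes have trace below a given bound. A limit of quasi-Fuchsian representations with these properties is discrete and injective, has no accidental parabolics, and by [6] has no degenerate end. It is therefore quasi-Fuchsian. Being quasi-Fuchsian is an open condition, so it holds along the whole path. □

**1.2. Definition.** Let $\alpha,\beta$ be slopes and $1\le m,n\le\infty$. To the two ends of $\mathbb T\times[0,1]$ attach solid tori with meridians $\alpha$ and $\beta$, whose cores are singular of orders $m$ and $n$. If an order is $\infty$, attach nothing at that end. The involution $-1$ of $\mathbb T$ extends, and we call the quotient orbifold a *model*. Its singular set consists of four *vertical arcs* of order two and of the *tunnels*, which are the images of the cores. Rotations about vertical arcs are odd, and rotations about tunnels are even.

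For $m,n\ge2$, let $\mathcal O(\alpha,\beta;m,n)$ be the complement in the model of the closed vertical arc through $0\in\mathbb T$. Its fundamental group is $\Pi/\langle\!\langle\alpha^m,\beta^n\rangle\!\rangle$, where a relator with exponent $\infty$ is omitted.

We use the following results on 3-orbifolds.

(a) A hyperbolic orbifold with finitely generated group is the interior of a compact irreducible orbifold, in whose boundary the cusps appear as Euclidean suborbifolds [3, Section 5].

(b) An orbifold with finitely generated group has a compact core that meets the boundary in any prescribed compact suborbifold [10].

(c) A compact orbifold without bad 2-suborbifolds is finitely covered by a manifold [4, Corollary 1.3]. In particular its local groups inject into its fundamental group.

(d) Smooth actions of finite groups on $S^3$, $S^2\times S^1$, $D^2\times S^1$ and $T^2\times I$ are conjugate to isometric actions for the standard geometries [9], [16].

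## 2. FILLING THE CUSP

**2.1. Lemma.** *Let $\mathcal Q$ be a compact 3-orbifold without bad 2-suborbifolds. Suppose that $\pi_1\mathcal Q$ is generated by four half-turns with product $1$. Coning off the spherical boundary components of $\mathcal Q$ gives a model, in which the four half-turns are odd.*

*Proof.* The group is a quotient of $\overline\Pi$. By (c), $\mathcal Q$ has a finite regular manifold cover with group $1$, $\mathbb Z$ or $\mathbb Z^2$. After coning off spheres, this cover is one of the manifolds in (d). So $\pi_1\mathcal Q$ acts isometrically on $S^3$, $S^2\times\mathbb R$, $D^2\times\mathbb R$ or $\mathbb R^2\times I$.

If four half-turns in $\mathrm{SO}(3)$ have product $1$, their axes are coplanar. Indeed, either the product of the first two is a nontrivial rotation, whose axis is perpendicular to all four, or the axes coincide in pairs.

In the case of $S^3$, apply this to both factors of $\mathrm{SO}(4)/\pm1=\mathrm{SO}(3)\times \mathrm{SO}(3)$. In suitable coordinates on $\mathbb C^2$, all four half-turns have the form $(z_1,z_2)\mapsto(c_1\bar z_1,c_2\bar z_2)$.

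In the other cases the group is infinite, so the four half-turns invert its even subgroup. On $S^2\times\mathbb R$ and $D^2\times\mathbb R$ they therefore reverse $\mathbb R$ and act as reflections on the first factor. By the same observation they all have the form $(\zeta,t)\mapsto(c\bar\zeta,c'-t)$. On $\mathbb R^2\times I$ the even elements are translations and the odd ones are point reflections of $\mathbb R^2$.

In each case the even subgroup lies in a two-dimensional abelian group of isometries. Its generic orbits become tori in the quotient by the even subgroup, and the odd elements act on these tori as $-1$. This is the description of a model. □

From now on $\Gamma$ is discrete, $\Gamma_\infty$ is the stabilizer of $\infty$, and $\mathcal C$ is the compactification of $\mathbb H^3/\Gamma$ given by (a).

**2.2. Proposition.** *Suppose that the cusp of $K$ is not rigid. Then there are slopes $\alpha,\beta$, orders $2\le m,n\le\infty$, and an isomorphism*
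$$F/\langle\!\langle\alpha^m,\beta^n\rangle\!\rangle\to G$$
*taking $\kappa$ to a conjugate of $\rho(\kappa)^{\pm1}$. If $m,n$ are finite and $\alpha\neq\beta$, then $\mathbb H^3/\Gamma=\mathcal O(\alpha,\beta;m,n)$.*

*Proof.* Write $K=K_0^j$, where $K_0$ is a primitive translation in $\Gamma_\infty$. The cusp is an annulus or a torus, or the quotient of one by a half-turn. Attach to it a two-handle or a solid torus, or the corresponding quotient, with meridian $K_0$ and with core $k$ singular of order $2j$. The resulting orbifold $\mathcal Q$ has group $\Gamma/\langle\!\langle K^2\rangle\!\rangle$.

A bad 2-suborbifold of $\mathcal Q$ would meet $k$ once and have at most one other cone point. Then $K_0$ would have finite order in $\Gamma$, which is false. So by (c), $P,Q,R,K$ are half-turns in $\pi_1\mathcal Q$, and Lemma 2.1 gives a model. Since $K$ is odd, $k$ lies in the vertical arcs and $j=1$.

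Let $\bar k$ be the closed edge or circle of the singular set of the model that contains $k$. If a coned-off boundary sphere has just two cone points and one of them lies on $k$, then so does the other, again because $K$ has infinite order. Hence $\bar k\cap\mathcal Q=k$, and $\Gamma$ is the fundamental group of the complement of $\bar k$ in the model.

Suppose that a tunnel has order $1$. Then $\bar k$ contains at least two vertical arcs. It is a closed curve, or an arc with both ends on the boundary, or it forms a closed curve together with the other tunnel, of order $n\ge2$. The model has underlying space a sphere or a ball. Linking number with this curve, taken modulo $n$ in the last case, is a nontrivial homomorphism on $\Gamma$. It kills the half-turns about the remaining vertical arcs. But $P,Q,R$ are such half-turns and generate $\Gamma$, a contradiction.

So $m,n\ge2$, the edge $\bar k$ is a single vertical arc, and $\Gamma\cong\Pi/\langle\!\langle\alpha^m,\beta^n\rangle\!\rangle$ with $K$ the meridian of $\bar k$. Both $G$ and the image of $F$ are the even subgroup. The conjugating element for $\kappa$ can be taken in $G$, because $K$ is odd and commutes with $K^2$. The last statement holds because $\mathcal C$ has no spherical boundary components. □

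## 3. RIGID CUSPS

Let $L$ be the translation subgroup of $\Gamma_\infty$.

**3.1. Lemma.** *The cusp of $K$ is not of type $(2,3,6)$ or $(2,4,4)$.*

*Proof.* We lower the order of one singular edge of $\mathcal C$ that ends at the cusp, and cone off the cusp. This creates no bad 2-suborbifold: by irreducibility, a sphere in $\mathcal C$ with two cone points has both on the same edge. So the local group at the new vertex injects into the new fundamental group, which is a quotient of $\Gamma$.

For type $(2,3,6)$, change $6$ to $3$. The new local group is $A_4$, and $L$ maps into its Klein four-group. Thus $K^2$ is killed, and $A_4$ lies in a quotient of $\overline\Pi$. This is impossible, since $A_4$ has no abelian subgroup of index at most two.

For type $(2,4,4)$, let $\theta_1,\theta_2$ be the generating rotations of order $4$, and change the order of $\theta_1$ to $2$. Again $L$ maps into a Klein four-group, so the new group is a quotient of $\overline\Pi$.

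If $\theta_1$ and $\theta_2$ belong to different edges, the new local group is dihedral of order $8$. Then parity is well defined and $\theta_2$ is even. By symmetry $\theta_1$ is even too. If they belong to the same edge, they become distinct conjugate involutions. The new group is then not abelian, so parity is well defined, and $\theta_1,\theta_2$ have the same parity. In both cases all of $L$ is even. But $K\in L$ is odd. □

**3.2. Proposition.** *The cusp of $K$ is not rigid.*

*Proof.* It remains to exclude the type $(3,3,3)$. Suppose it occurs, and let $\theta\in\Gamma_\infty$ have order $3$.

*Step 1: $\Gamma$ splits.* The matrix entries of $\Gamma$ generate a finitely generated field. Choose a discrete valuation on it with residue characteristic $2$, and let $\Gamma$ act on the associated tree [20].

Suppose that $\Gamma$ fixes a vertex. Then it can be reduced to $\mathrm{SL}_2$ of the residue field. Since $\operatorname{tr}K=\pm2$ and $\operatorname{tr}\theta=\pm1$, the reduction kills $K^2$ but not $\theta$. So the image is a quotient of $\overline\Pi$ with an element of order $3$, and parity is well defined. But $\Gamma_\infty$ is generated by elements of order $3$, so $K$ is even. This is a contradiction.

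Thus $\Gamma$ fixes no vertex. The triangle group $\Gamma_\infty$ does fix one. The construction of [8], with the equivariant loop theorem, gives a properly embedded $\pi_1$-injective 2-suborbifold $\mathcal S\subset\mathcal C$ with the following properties. It is disjoint from the cusp, no component is parallel to the cusp, and $\Gamma$ has no fixed point in the tree dual to $\mathcal S$. We work with this tree from now on. Let $v_0$ be the vertex fixed by $\Gamma_\infty$ that corresponds to the complementary region $\mathcal R$, in the universal cover, adjacent to the horosphere at $\infty$.

*Step 2: no nontrivial element of $L$ fixes an edge.* Otherwise some nontrivial $\tau\in L$ preserves a lift $\widetilde{\mathcal S}$ in $\partial\mathcal R$. The stabilizer of $\widetilde{\mathcal S}$ in $L$ has rank one, as no component of $\mathcal S$ is parallel to the cusp. So $\widetilde{\mathcal S}$ and $\theta\widetilde{\mathcal S}$ project to disjoint surfaces in the boundary of the manifold $\mathcal R/L$. They contain curves $c_1',c_2'$ representing $\tau$ and $\theta\tau\theta^{-1}$. These are homologous to curves $c_1,c_2$ on the cusp torus with $c_1\cdot c_2\ne0$. The classes $c_1-c_1'$ and $c_2-c_2'$ bound in $\mathcal R/L$ and have nonzero intersection number on its boundary, which is impossible.

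*Step 3: choice of a basis.* Pull the midpoints of the edges back to $S^2(2,2,2,\infty)$ by an equivariant map. Curves bounding discs with at most one cone point can be removed, and by Step 2 no curve is parallel to the cusp. The remaining curves are all parallel. So, for a suitable basis, each of
$$H=\langle K,P\rangle,\qquad D=\langle Q,R\rangle$$
fixes a vertex. By Step 2, $H$ fixes only $v_0$. Let $\sigma$ be the shortest path from $v_0$ to a vertex fixed by $D$. It is nontrivial and is fixed by $X=PK=QR$. The stabilizer in $D$ of its last edge is $\langle X\rangle$.

*Step 4: the cusp of $K$ in $H$ is not rigid.* The half-turn $P$ does not fix $\infty$. The half-turn $J$ with fixed points $\infty$ and $P(\infty)$ commutes with $P$ and inverts $K$. So $\langle H,J\rangle$ is discrete. It is generated by the half-turns $P$, $PJ$, $JK$, whose product is $K$. Its cusp group contains $J$, so by Lemma 3.1 it is not rigid. The same then holds for $H$.

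*Step 5: the stabilizer $E$ in $H$ of the first edge of $\sigma$ is $\langle X\rangle$.* Suppose that $E$ is larger. Then $E$ is infinite. Indeed, if $X$ is elliptic, then $H$ is a discrete Fuchsian group with a parabolic $PX$, hence the Hecke group $\langle P\rangle*\langle X\rangle$, in which $\langle X\rangle$ is a maximal finite subgroup.

So the boundary of $\mathcal R/H$ contains a compact connected $\pi_1$-injective suborbifold $\mathcal S_1$ whose group is an infinite subgroup of $E$ properly containing $\langle X\rangle$. By (b), take a compact core of $\mathcal R/H$ that contains $\mathcal S_1$ and a core of the cusp of $K$. Fill the cusp as in Proposition 2.2. Lemma 2.1 applies to the result, with the half-turns $P,P,K,K$.

Let $\mathcal B$ be the boundary component of the filled orbifold that contains $\mathcal S_1$. Suppose that a component of $\mathcal B\setminus\mathcal S_1$ has positive Euler characteristic. It is then a disc with at most one cone point. Its boundary has infinite order in $H$, so it has a cone point on $k$. This contradicts Step 2. Hence
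$$0\le\chi(\mathcal B)\le\chi(\mathcal S_1)\le0 .$$
So the model has an open end. Its group is dihedral, so it is a ball with two unknotted singular arcs, one of which contains $k$. Therefore $H\cong\mathbb Z*\mathbb Z_2$, and $H=\langle K\rangle*\langle P\rangle$ because this group is Hopfian. Moreover $\mathcal S_1\neq\mathcal B$ and $\chi(\mathcal S_1)=0$, so $\pi_1\mathcal S_1$ is virtually cyclic. But $X=PK$ generates a maximal virtually cyclic subgroup of this free product. This proves Step 5.

By Steps 3 and 5, the Bass–Serre tree of $H*_{\langle X\rangle}D$ maps to our tree locally injectively, hence injectively. Thus the stabilizer of $v_0$ in $\Gamma$ is $H$. So $\Gamma_\infty\subset H$, contradicting Step 4. □

## 4. DIAGRAMS FOR GENERATING PAIRS

In Sections 4–6, $G=F/\langle\!\langle\alpha^m,\beta^n\rangle\!\rangle$ is a Kleinian group as in Proposition 2.2, with $m,n$ finite and $\alpha\ne\beta$. Let $\rho_0\colon F\to G$ be the quotient map. The singular set of $\mathbb H^3/G$ consists of two properly embedded lines. So $\alpha$ and $\beta$ have orders $m$ and $n$, each generates its own centralizer, and every element of finite order is conjugate to a power of one of them. Our aim is the following.

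**4.1. Theorem.** *Let $\rho\colon F\to G$ be an epimorphism taking $\kappa$ to a conjugate of $\rho_0(\kappa)^{\pm1}$. Then $\rho=\rho_0\circ\varphi$ for an automorphism $\varphi$ of $F$.*

Let $\Delta\geq 1$ be the intersection number of $\alpha$ and $\beta$. Choose coordinates $(\xi,\eta)$ in which
$$\alpha=(\Delta,0),\qquad\beta=(0,\Delta),\qquad\Lambda=\{(i,j)\in\mathbb Z^2: j\equiv pi \bmod\Delta\},$$
with $p$ prime to $\Delta$. Represent $\alpha$ and $\beta$ by the horizontal and vertical lines at half-integer levels. We freely reflect and interchange the coordinates.

The two slopes have a common neighbor exactly when $p\equiv\pm1$. In that case there is a basis $(\alpha,b)$ with $\beta=\alpha^{\pm1} b^\Delta$. If also $m=n=2$, then $b^\Delta$ generates a nontrivial cyclic normal subgroup, which is impossible in a non-elementary group. Hence:

(4.1) *If $m=n=2$, then $p\not\equiv\pm1$, and so $\Delta\ge5$.*

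A *rectangle* is a product of two closed intervals with half-integer endpoints. It has width $w$ and height $h$, and is *degenerate* if $wh=0$. Its *cells* are the integer points in it. *Lattice point* always means a point of $\Lambda$, and a rectangle is *empty* if it contains none. The *defect* of a rectangle is $\delta=\Delta-w-h$. An empty nondegenerate rectangle with $\delta=0$ is *tight*.

**4.2. Lemma.** (1) *An empty nondegenerate rectangle has $\delta\ge0$.*

(2) *If $p\not\equiv\pm1$, a tight rectangle is either the $(\Delta-1)\times1$ rectangle between consecutive lattice points in a row (type $\mathsf W$), or the $1\times(\Delta-1)$ rectangle between consecutive lattice points in a column (type $\mathsf H$).*

(3) *A rectangle containing exactly one lattice point either has $w,h\le\Delta$ and $\delta\ge-1$, or is* long: *one side has length $1$ and the other has length strictly between $\Delta$ and $2\Delta$.*

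*Proof.* Each row and column meets $\Lambda$ with period $\Delta$. If $w\le\Delta$, the lattice points in the $w$ columns have distinct heights modulo $\Delta$. This gives (1) and (3).

For a tight rectangle, multiplication by $p$ takes an interval of $w$ residues onto an interval $I$. So exactly one element of $I+p$ lies outside $I$. If $2\le w\le\Delta-2$, this forces $p\equiv\pm1$. □

**4.3. Definition.** A *diagram* is a closed oriented surface $\Sigma$ with the following data.

(1) There are disjoint discs in $\Sigma$, the *holes*, each called horizontal or vertical.

(2) There are disjoint *arcs*, each joining a horizontal hole to a vertical hole. They cut the complement of the holes into octagons, the *tiles*, each bounded by four arcs and four *sides*.

(3) There is a map $f$ from the union of the tiles to $\mathbb T$. It collapses each arc to a point and then maps each tile affinely onto a rectangle. Sides on horizontal holes go to horizontal sides. We identify each tile with its rectangle.

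(4) One tile $t_*$ contains exactly one lattice point, the image of a point $*$. All other tiles are empty.

The boundary of a hole covers $\alpha$ or $\beta$ with some *degree* $d$. We distinguish two situations.

(I) No primitive element has $\rho$-image of finite order. We take $\Sigma$ to be a torus and require the degrees to be divisible by $m$ or $n$, according to the type of the hole. Then $f$ induces a homomorphism $\pi_1(\Sigma\setminus *)\to G$. We require this to be $\rho$, up to conjugation and automorphisms of $F$.

(II) Some primitive $u$ has $\rho$-image of finite order. Cut the torus along $u$ and cap it off by two *marked* holes, so that $\Sigma$ is a sphere. The divisibility condition is imposed on the unmarked holes only. We require $f$ to induce the restriction of $\rho$ to the resulting pair of pants. The marked holes have nonzero degree, because $\rho(u)\ne1$.

Diagrams exist by van Kampen's construction. Take disjoint copies of $\alpha$ and $\beta$, and attach discs to them by maps of degrees $m$ and $n$. Join them by an edge for each point of $\alpha\cap\beta$, and attach an octagon for each empty rectangle. This complex has fundamental group $G$. Represent $\rho$ by a map into it that sends the peripheral loop around the unit square centered at $0$. Make the map transverse to the centers of the octagons and the midpoints of the edges. The surface is then divided into tiles, bands, and regions mapping into the two coned circles. Inserting degenerate tiles cuts the regions into discs.

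A diagram is *minimal* if it has the least possible number of holes. In (II), a diagram is *standard* if it has a single tile, of size $\Delta\times1$ or $1\times \Delta$, two opposite sides of which are the whole boundaries of the marked holes.

**4.4. Lemma.** *A minimal diagram has no degenerate tile.*

*Proof.* Suppose that $t$ has height zero, so that $f(t)\subset\alpha$. Let $U$ be the union of $t$ and the holes along its horizontal sides. If these holes are different, $U$ is a disc.

If they are the same, $U$ is an annulus whose core has image of finite order. In (I) the core must then separate, and it is not peripheral because $\rho(\kappa)$ has infinite order. So in both situations some component of $\Sigma\setminus U$ is a disc not containing $*$. This disc contains a vertical hole. Add the disc to $U$.

Now make $U$ a single horizontal hole. It does not contain both marked holes, for then its boundary would be peripheral and of finite order. If it contains one, it becomes a marked hole. Otherwise its boundary is trivial in $G$, and its degree is divisible by $m$. At each remaining end of $t$, merge the two arcs into one. The new diagram has fewer holes. □

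**4.5. Lemma.** *Either some minimal diagram is standard, or no minimal diagram has a hole of degree zero.*

*Proof.* Among the minimal diagrams with a vertical hole of degree zero, choose one for which the sum of the heights of the tiles is least. The boundary of that hole maps to a closed path in a vertical line. At its highest point $(\xi_0,\eta_0)$ there is an arc, and the tiles $t_1,t_2$ on either side of the arc both extend downwards from this corner. Let $(\xi_i,\eta_i)$ be the opposite corner of $t_i$, where $\eta_1\le\eta_2<\eta_0$.

Suppose that $t_1\ne t_2$. Delete the arc and divide the resulting disc along a different arc into the two rectangles
$$[\xi_0,\xi_1]\times[\eta_1,\eta_2]\quad\text{and}\quad[\xi_1,\xi_2]\times[\eta_2,\eta_0],$$
where the intervals are unordered. They lie in the union of the two old rectangles and have disjoint interiors. Comparing winding numbers shows that 4.3(4) still holds. The holes, their degrees and the induced homomorphism are unchanged, and the sum of the heights has decreased. This is a contradiction.

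So $t_1=t_2$. As $\Sigma$ is oriented, the two identified arcs of this tile are separated by one side, which is then the whole boundary of a hole. It is not a vertical side, since our hole has degree zero. So it is the top side, and $w=|d|\Delta$. By Lemma 4.2 the tile is $t_*$, with $h=1$ and $|d|=1$, and the hole is marked. The same argument applies at the lowest point, so the diagram is standard. Horizontal holes are treated in the same way. □

*4.6. Remark.* Suppose that $m=2$ and $t_*$ has height $1$. Replace $t_*$ by the rectangle of width $2\Delta-w$ that extends in the opposite direction from one of its vertical sides. This rectangle also contains exactly one lattice point. Each horizontal side changes by $\alpha^{\pm2}$, so the new diagram represents the same homomorphism and is still minimal. We call this move *reflection*. By using it we may assume that $t_*$ is not long horizontally if $m=2$, and not long vertically if $n=2$.

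## 5. COUNTING TILES

Take a minimal diagram normalized as in Remark 4.6, and assume that no minimal diagram is standard. Let $\varepsilon$ be the total length of the sides that run against the direction given by the degree of their hole. Adding the lengths of all sides gives
$$\sum_{\text{tiles}}(w+h)=\frac\Delta2\sum_{\text{holes}}|d|+\varepsilon .$$
The number of holes minus the number of tiles is $\chi(\Sigma)$. Therefore
$$\sum_{\text{tiles}}\delta+\varepsilon+\frac\Delta2\sum_{\text{holes}}(|d|-2)=-\Delta\,\chi(\Sigma).\tag{5.1}$$
By Section 4, every term on the left is non-negative, with two exceptions. We have only $\delta(t_*)\ge-\Delta$, and a marked hole may have $|d|=1$.

**5.1. Proposition.** *Theorem 4.1 holds in situation* (II).

*Proof.* We first show that some minimal diagram is standard. If $\Delta=1$, the only tile is $t_*$, and the diagram is standard.

Let $\Delta\ge2$, and suppose that none is standard. The right side of (5.1) is $-2\Delta$, so all the estimates are equalities. Thus $\varepsilon=0$, marked holes have $|d|=1$, the other holes have $|d|=2$, and $t_*$ is long, say horizontally. Its horizontal sides are longer than $\Delta$, so they lie on unmarked holes. Hence $m=2$, contrary to Remark 4.6.

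A standard diagram is the torus $\mathbb T$ cut along one of the two slopes, say $\alpha$. So there are bases $(u,v)$ and $(\alpha,b)$ such that, after conjugation, $\rho(u)=\rho_0(\alpha)$ and $\rho(v^{-1}uv)=\rho_0(b^{-1}\alpha b)$. Since $\alpha$ generates its centralizer, $\rho(v)=\rho_0(\alpha^kb)$ for some $k$. □

**5.2. Proposition.** *In situation* (I), *up to interchanging the coordinates, one of the following holds.*

(A) *$(m,n)=(3,2)$ and $\Delta\geq 2$. There are exactly two horizontal holes, of degrees $\pm3$. The tile $t_*$ has size $(2\Delta-1)\times1$, all other tiles are tight, and $\varepsilon=0$.*

(B) *$m=n=2$, all degrees are $\pm2$, the tile $t_*$ is not long, and $\sum\delta+\varepsilon=0$.*

*Proof.* In $H_1(\mathbb T)$ the degrees of the horizontal holes add up to zero, as do those of the vertical holes. So there are at least two holes of each type, hence at least four tiles, and $\Delta\ge2$. Also $\sum(|d|-2)\ge2$ unless all degrees are $\pm2$.

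If $t_*$ is not long, then $\delta(t_*)\ge-1$, and (5.1) gives (B). If it is long horizontally, then $m\ge3$, and (5.1) forces equality in every estimate. This is (A). □

## 6. THE EXCEPTIONAL DIAGRAMS

When $\varepsilon=0$, the two tiles at any arc are diagonally opposite across their common corner. So the tiles along a hole lie alternately on its two sides, and adjacent tiles are mapped with opposite orientations. Opposite sides of a tile lie on different holes, because they run in opposite directions. We denote corners by NE, NW, SE and SW.

**6.1. Lemma.** *Case* (A) *does not occur.*

*Proof.* Suppose first that $p\not\equiv\pm1$. Each corner of a tile is then a corner of the unit square centered at a unique lattice point. The four lattice points attached to one tile in this way are congruent modulo $\Delta\mathbb Z^2$. So $f$ lifts to $\mathbb R^2/\Delta\mathbb Z^2$. Hence $\rho$ does not map onto the quotient $\Lambda/\Delta\mathbb Z^2\cong\mathbb Z_\Delta$ of $G$, a contradiction.

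We may now take $p=1$. The lattice points lie on the diagonals $\xi-\eta\in\Delta\mathbb Z$. A tight tile lies between two consecutive diagonals, with its NW and SE corners on them.

Follow the hole below $t_*$ to the right, starting from the SE corner of $t_*$, which lies on a diagonal. The remaining length is $\Delta+1$. It is therefore taken up by three tiles $t_1,t_2,t_3$ of widths $k$, $\Delta-k$, $1$, where $0<k<\Delta$. Following the other horizontal hole to the left from $t_*$, we meet the same tiles with $t_2$ in the middle. They come in the order $t_1,t_2,t_3$, since the reverse order would make $\Sigma$ a sphere.

Join the two holes by three paths: across $t_*$ to the left of $*$, across $t_1$, and across $t_2$. These form a spine of $\Sigma\setminus*$. Let $a$ be the horizontal loop and $b$ the loop in direction $(1,1)$, both based between two diagonals. The three paths read
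$$b,\qquad a^2b^{k-\Delta}a^{-2},\qquad a^2b^ka^{-2}.$$
Since $a^3=1$, the image of $\rho$ is conjugate to $\langle g,g'\rangle$, where
$$g=b^\Delta,\qquad g'=b^kc^{-1},\qquad c=aba^{-1}.$$

Now $G=M*_{\langle g\rangle}\langle b\rangle$, where $M=\langle a,g\mid a^3,(ga^{-1})^2\rangle$ is the modular group. In the Bass–Serre tree, let $o$ and $o'$ be the adjacent vertices fixed by $b$ and by $M$. Consider the path
$$o,\quad o',\quad ao,\quad co',\quad co .$$
The element $g$ fixes $o$ and all its neighbors. No nontrivial power of $g$ fixes $ao$, since $\langle g\rangle\cap a\langle g\rangle a^{-1}=1$. The corresponding statements hold for $g'^{-1}gg'=cgc^{-1}$ at the other end of the path. Finally, $g'$ takes $co$ to $o$, and takes $co'$ to $b^ko'\ne o'$.

So the loop of groups obtained by identifying the ends of the path is immersed, and $\langle g,g'\rangle$ is free. But $G$ has torsion. □

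We turn to case (B), where $p\not\equiv\pm1$ and $\Delta\geq5$. Write $w,h$ for the dimensions of $t_*$.

**6.2. Lemma.** *In case* (B), *$w,h\ge2$, $w+h=\Delta+1$ and $\varepsilon=0$. There is a tile $r$ of size $(\Delta-w)\times(\Delta-h)$, and all tiles other than $t_*$ and $r$ are tight. Each of the four holes of $t_*$ carries exactly $t_*$, $r$, one $\mathsf W$ and one $\mathsf H$.*

*Proof.* We have $\delta(t_*)\in\{0,-1\}$ and $\varepsilon\le1$. If $h=1$, then $w\ge4$, so both horizontal sides of $t_*$ run with their holes. Reflection then produces holes of degree zero, contrary to Lemma 4.5. So $h\ge2$, and likewise $w\geq2$.

Suppose that $\varepsilon=1$. Then all tiles but $t_*$ are tight, and just one side runs against its hole. We may assume it is the right side of a tile $\mathsf W$. At both ends of this side the vertical hole turns back and the horizontal holes do not. So both neighboring tiles there contain the lattice point to the right of $\mathsf W$. Both are $t_*$, and its lattice point is both its NW and its SW cell. This gives $h=1$. Hence $\varepsilon=0$.

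So either all tiles but $t_*$ are tight, or $\delta(t_*)=-1$ and exactly one further tile $r$ is not tight, with $\delta(r)=1$. We will use the following observation.

(6.1) *If the neighbor of a tile at a corner is a $\mathsf W$, there is a lattice point just outside the corner cell in the same column. If the neighbor is an $\mathsf H$, there is one just outside the corner cell in the same row.*

In particular two tight tiles of the same type are never adjacent, because $(1,\pm1)\notin\Lambda$. So along a hole, consecutive tight tiles alternate between the lengths $1$ and $\Delta-1$. The total length along each hole is $2\Delta$.

Suppose that the hole along a horizontal side of $t_*$ carries no other non-tight tile. The other tiles on it are odd in number, and their total length lies in $[\Delta+1,2\Delta-2]$. So they are $\mathsf H,\mathsf W,\mathsf H$. Thus $w=\Delta-1$, and that row of $t_*$ has a lattice point beyond each end. This cannot happen for both the top and the bottom row, since $1\le h-1<\Delta$. So $r$ exists and shares a horizontal hole with $t_*$. In the same way it shares a vertical hole.

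Suppose that the bottom hole of $t_*$ is not shared. Then $t_*$ has size $(\Delta-1)\times2$, and both vertical holes are shared. The tile $r$ has a horizontal hole that otherwise carries only tight tiles. The same count shows that $r$ has size $1\times(\Delta-2)$. Each vertical hole of $t_*$ has remaining length $\Delta$, which is taken by one $\mathsf W$ and one $\mathsf H$. Read upwards, the cyclic order on it is $\mathsf H,t_*,r,\mathsf W$ or $\mathsf H,t_*,\mathsf W,r$. There are three possibilities.

- If both holes have the first order, the top hole of $t_*$ carries only $t_*$ and $r$, and has length $\Delta$.
- If both have the second order, (6.1) gives two lattice points in one row at distance $\Delta-2$.
- If the orders differ, (6.1) gives lattice points just above and just below $r$, at distance $\Delta-1$.

All three are impossible. By symmetry, all four holes of $t_*$ are shared with $r$.

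On each of these holes the tight tiles form two runs, with an even number of tiles in all. Their total length is therefore $0$, $2$, $\Delta$, $\Delta+2$, or at least $2\Delta-2$. On a horizontal hole this length is $h+h(r)\ge3$, and on a vertical hole it is $w+w(r)\ge3$. These two numbers add up to $2\Delta$, so both equal $\Delta$. □

**6.3. Lemma.** *The tiles $t_*$ and $r$ are not mapped with the same orientation.*

*Proof.* Suppose they are. Then they are not adjacent, and the neighbors of $t_*$ are alternately $\mathsf W$ and $\mathsf H$. After a reflection of coordinates, the $\mathsf W$'s are at the NE and SW corners.

The four lattice points given by (6.1) span a parallelogram with edge vectors $(w,1)$ and $(-1,h)$. Its interior integer points are the cells of $t_*$. Pick's theorem for $\Lambda$ gives $wh+1=2\Delta=2(w+h-1)$. So $w=h=3$, $\Delta=5$ and $p=2$, and the lattice point of $t_*$ is its center. We take this point as the origin.

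Every hole carries four tiles, so the diagram is a quotient of the square tiling of the plane. In this tiling $r$ occupies all four positions diagonal to $t_*$. Hence there are just four tiles. The two paths from $*$ to itself across $\mathsf W$ and across $\mathsf H$ are disjoint and represent neighboring slopes of $\Sigma$.

The first path maps to the broken line through $(0,0)$, $(\frac32,\frac32)$, $(\frac{11}2,\frac52)$, $(7,4)$. In the complement of $\Lambda$ this is homotopic to the straight segment. By the symmetry of $\Lambda$ under a quarter turn, the second path is homotopic to the segment from $0$ to $(4,-7)$. So two neighboring slopes have, under $\rho$, the traces that $(7,4)$ and $(4,-7)$ have under $\rho_0$.

Put $e_1=(2,-1)$ and $e_2=(1,2)$. Then $\alpha=2e_1+e_2$ and $\beta=2e_2-e_1$, and both have trace zero under $\rho_0$. Solving the trace relations shows that, up to signs and complex conjugation, the traces of $e_1$, $e_2$, $e_1+e_2$, $e_2-e_1$ are
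$$e^{-i\pi/6},\quad e^{i\pi/6},\quad e^{i\pi/3},\quad e^{-i\pi/3}.$$
So $(7,4)=2e_1+3e_2$ has trace $e^{i\pi/6}(e^{2i\pi/3}-2)$, and $(4,-7)=3e_1-2e_2$ has the conjugate trace. Thus $\rho$ has a Markoff triple
$$x=\bar y=\frac{3\sqrt3+i}2,\qquad z=\frac{7+i\sqrt3}2 .$$
Here $|x|^2=7$ and $|z|^2=13$. The real parts in Lemma 1.1 are $25/91$, $41/182$ and $1/2$. So $\rho$ is injective, although $G$ has torsion. □

**6.4. Lemma.** *Case* (B) *does not occur.*

*Proof.* By Lemmas 6.2 and 6.3, $r$ is adjacent to $t_*$ at two opposite corners, say NE and SW. The other two corners of $t_*$ have tight neighbors.

*Step 1: we may assume that $p=2$ and $h\in\{2,3\}$.* Interchange the coordinates so that $h\le w$. Then $2(h-1)<\Delta$. Number the cells of $t_*$ by $[1,w]\times[1,h]$. Since $r$ is empty, the lattice points of its $h-1$ columns lie in the rows of $t_*$. If $h\geq 3$, their heights form an arithmetic progression whose difference has modulus at least $2$. So $h=2$, or $h=3$ and $p\equiv\pm2$.

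If $h=2$, a half-turn of the plane lets us assume that $(w+1,2)$ is a lattice point. By (6.1) at the SE corner, so is $(w,0)$. Hence $p\equiv2$. If $h=3$ and $p\equiv-2$, then $(w+1,3)$ and $(w,0)$ are lattice points for the same reason. Then $\Delta=5$ and $w=3$, and interchanging the coordinates gives $p\equiv2$.

*Step 2: $\rho$ and $\rho_0$ agree on a pair of pants.* Move the origin to the lattice point of $t_*$. The path from $*$ to itself across $r$ maps to a broken line from $0$ to $(\Delta,\Delta)$, passing through the SW and NE corners of $r$. The function $2\xi-\eta$ takes the values $\Delta-\frac32$ and $\frac52$ at these corners if $h=2$, and the values $\Delta-\frac72$ and $\frac72$ if $h=3$.

So the broken line stays in the strip $0<2\xi-\eta<\Delta$, which contains no lattice points. It is therefore homotopic to the straight segment. Consider a regular neighborhood of the path. After changing $\rho$ by an automorphism of $F$, we obtain a basis $(u,v)$, with $u$ of slope $(\Delta,\Delta)$, such that $\rho$ and $\rho_0$ agree on $u$ and on $v^{-1}uv$.

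*Step 3: $\rho_0(u)$ is parabolic.* Let $b=(1,2)$ have trace $x$ under $\rho_0$, and let $y_k$ be the trace of $kb-\beta$. Then $y_0=0$, $y_1^2=-x^2\neq0$ and $y_{k+1}=xy_k-y_{k-1}$. Write $\Delta=2j+1$. The slope $\alpha$ is the sum of $jb-\beta$ and $(j+1)b-\beta$, and it has trace zero. So $y_{j+1}^2=-y_j^2$ and $x=y_jy_{j+1}$. Hence
$$y_1y_\Delta=y_{j+1}^2-y_j^2=-2y_j^2=\pm2y_1 .$$
As $u=\Delta b-\beta$, its trace is $\pm2$.

We may thus normalize so that $u$ acts as $z+2$, while $\rho_0(v)=\mu_0+1/z$ and $\rho(v)=\mu+1/z$. Translation by $\mu-\mu_0$ lies in $G$. The group $G=G[\mu]=G[\mu_0]$ is a lattice and is not free. Since $G[c]$ is free for $|\operatorname{Im}c|>2$ (see [19, Section 3]), we have
$$0<|\operatorname{Im}\mu|,\ |\operatorname{Im}\mu_0|\le2 .$$

*Step 4: if $G[c]$ is discrete, then $c\in\mathbb Z$ or $|\operatorname{Im}c|>\frac23$.* Otherwise we may write $c=1+s+it\notin\mathbb Z$ with $|s|\le1$ and $|t|\le\frac23$. Up to sign, $ic$, $i(c-2)$ and $(c-1)^2+1$ are traces of primitive elements. By (1.1), the first two give $|s|\le t^2$, and so $t\ne0$. Then
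$$0<|(c-1)^2+1|^2=1+2(s^2-t^2)+(s^2+t^2)^2<1,$$
contrary to (1.1).

*Step 5.* In the present normalization $\Gamma=\langle z+2,\,-1/z,\,\mu_0-z\rangle$. Let $L\subset\mathbb C$ be its lattice of translations. A real translation shorter than $2$ would be $z\pm1$ by Shimizu's lemma, and would give an element of order $3$. There is no such element, so $L\cap\mathbb R=2\mathbb Z$. The group $\Gamma$ has only one cusp, so $L$ contains a conjugate of the odd element $K$. Hence $L=\langle2,\lambda\rangle$, where the translations in $G$ form $\langle2,2\lambda\rangle$. Put $\ell=|\operatorname{Im}\lambda|$. For each $c\in\mu_0+L$, the group $G[c]$ lies in $\Gamma$, so Step 4 applies to $c$.

Suppose that $\mu\not\equiv\mu_0\bmod2$. Then $\operatorname{Im}(\mu-\mu_0)$ is a nonzero multiple of $2\ell$. If $\mu_0+L$ had no real point, Step 4 would give $\ell>\frac43$. A point of $\mu_0+L$ with imaginary part strictly between those of $\mu$ and $\mu_0$ would then violate Step 4.

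So $\mu_0+L$ contains an integer $c$, and $\ell>\frac23$. The imaginary parts of $\mu$ and $\mu_0$ lie in $\{\pm\ell,\pm2\ell\}$, and they must be opposite. Then $\mu+\mu_0-2c\in L\cap\mathbb R=2\mathbb Z$.

Thus $\mu\equiv\pm\mu_0\bmod2$. So $\rho$ and $\rho_0$ are conjugate in $\mathrm{PSL}(2,\mathbb C)$, up to an automorphism of $F$. Some primitive element therefore has $\rho$-image of finite order, contrary to (I). □

*Proof of Theorem 4.1.* Situation (I) is impossible by Proposition 5.2 and Lemmas 6.1 and 6.4. Situation (II) is Proposition 5.1. □

## 7. PROOF OF MAIN RESULTS

*Proof of Theorem 7.1.* The group $\Gamma$ is discrete because $G$ has finite index in it. By Proposition 3.2, Proposition 2.2 applies.

If both orders are infinite, $G$ is free of rank two, and $\rho$ is injective because $F$ is Hopfian.

If only one order is finite, then $G\cong\mathbb Z_m*\mathbb Z$. The same holds if the slopes coincide, since the absence of bad suborbifolds then forces $m=n$. By Grushko's theorem, some basis of $F$ maps to generators of the two factors. This is case (2).

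In the remaining case, Theorem 4.1 and (4.1) give (3). The three cases are distinguished by the rank of the abelianization of $G$. □

*Proof of Theorem 7.2.* In case (3), Proposition 2.2 and Theorem 4.1 identify $\mathbb H^3/G$, with its marking, as the double cover of $\mathcal O(\alpha,\beta;m,n)$. This is the orbifold described in the statement. Outside the cusp of $K$, the ends are products over $S^2(k,k,\infty)$ for those $k=m,n$ with $k\ge3$. Such ends are geometrically finite and rigid. So the hyperbolic structure is unique, as in [3, Section 3].

It remains to show that $\mathcal O(\alpha,\beta;m,n)$ is hyperbolic, with parabolic meridian about the deleted arc, for all the allowed data. For $m=n=2$ it is the quotient by $\mathbb Z_2\times\mathbb Z_2$ of the complement of a 2-bridge link. The link is not a torus link because $p\not\equiv\pm1$, so it is hyperbolic [17]. For $m=2$ and $n\ge3$ the claim is [13, Proposition 6.7].

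Now let $m,n\ge3$, and give the deleted arc the order $\infty$. An essential 2-suborbifold with non-negative Euler characteristic would remain essential when $m$ is lowered to $2$, and its Euler characteristic would not decrease. So there is none. The boundary of the compactification is a sphere with four cone points. Hence we have a Haken pared orbifold, which is hyperbolic by [5, Theorem 8.3.9]. □

*Proof of Corollary 7.3.* In cases (2) and (3) of Theorem 7.1, $\rho(\alpha)$ has finite order. It is not the identity, since the group is not cyclic. So a torsion-free group belongs to case (1). A lattice in $\mathrm{PSL}(2,\mathbb C)$ is not free. □

## References

[1] C. Adams, *Hyperbolic 3-manifolds with two generators*, Comm. Anal. Geom. **4** (1996), 181–206.

[2] S. Aimi, D. Lee, S. Sakai and M. Sakuma, *Classification of parabolic generating pairs of Kleinian groups with two parabolic generators*, arXiv:2001.11662.

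[3] H. Akiyoshi, K. Ohshika, J. Parker, M. Sakuma and H. Yoshida, *Classification of non-free Kleinian groups generated by two parabolic transformations*, arXiv:2001.09564.

[4] M. Boileau, B. Leeb and J. Porti, *Geometrization of 3-dimensional orbifolds*, Ann. of Math. **162** (2005), 195–290.

[5] M. Boileau and J. Porti, *Geometrization of 3-orbifolds of cyclic type*, Astérisque **272** (2001).

[6] F. Bonahon, *Bouts des variétés hyperboliques de dimension 3*, Ann. of Math. **124** (1986), 71–158.

[7] B. H. Bowditch, *Markoff triples and quasifuchsian groups*, Proc. London Math. Soc. **77** (1998), 697–736.

[8] M. Culler and P. Shalen, *Varieties of group representations and splittings of 3-manifolds*, Ann. of Math. **117** (1983), 109–146.

[9] J. Dinkelbach and B. Leeb, *Equivariant Ricci flow with surgery and applications to finite group actions on geometric 3-manifolds*, Geom. Topol. **13** (2009), 1129–1173.

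[10] M. Feighn and G. Mess, *Conjugacy classes of finite subgroups of Kleinian groups*, Amer. J. Math. **113** (1991), 179–188.

[11] F. Guéritaud, *Veering triangulations and Cannon–Thurston maps*, J. Topol. **9** (2016), 957–983.

[12] T. Jørgensen, *On pairs of once-punctured tori*, Kleinian Groups and Hyperbolic 3-Manifolds, London Math. Soc. Lecture Note Ser. 299, 2003.

[13] D. Lee and M. Sakuma, *Epimorphisms from 2-bridge link groups onto Heckoid groups (I)*, arXiv:1205.4631.

[14] D. Lee and M. Sakuma, *Simple loops on 2-bridge spheres in Heckoid orbifolds for 2-bridge links*, arXiv:1206.4258.

[15] G. Martin and J. Schillewaert, *Kleinian groups generated by two elliptics of even order*, arXiv:2611.28494.

[16] W. Meeks and P. Scott, *Finite group actions on 3-manifolds*, Invent. Math. **86** (1986), 287–346.

[17] W. Menasco, *Closed incompressible surfaces in alternating knot and link complements*, Topology **23** (1984), 37–44.

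[18] Y. Minsky, *The classification of punctured-torus groups*, Ann. of Math. **149** (1999), 559–626.

[19] J. Parkkonen, *The outside of the Teichmüller space of punctured tori in Maskit's embedding*, arXiv:math/9606216.

[20] J.-P. Serre, *Trees*, Springer-Verlag, 1980.
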